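\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{lmodern,microtype,amsthm,amsmath,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\met}{\mathsf{d}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\TCD}{\mathrm{TCD}}
\newcommand{\wTCD}{\mathrm{wTCD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\supp}{spt}
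\DeclareMathOperator{\Lip}{Lip}

\title{Optimal transport and rectifiability of spacetimes with timelike lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[runin]{abstract}

\begin{document}
\setlength{\abstitleskip}{-\absparindent}
\abslabeldelim{\ \ }
\maketitle

\begin{abstract}
We prove that an infinitesimally Minkowskian $\TCD(K,N)$ space is rectifiable, has constant dimension $n\le N$, and is asymptotic to $n$-dimensional Minkowski space at almost every point, provided its time separation is uniformly Lipschitz and anti-Lipschitz away from the light cone. Neither a manifold structure nor a non-branching property is assumed. The proof rests on a synthetic Monge--Mather shortening principle: between interior times, optimal transports are bi-Lipschitz outside sets of small measure.
\end{abstract}

\section{Introduction}

Timelike lower Ricci curvature bounds can be expressed through optimal transport alone, by the work of McCann \cite{Mc} and Mondino--Suhr \cite{MS}. Cavalletti--Mondino \cite{CM} turned this into the timelike curvature-dimension condition $\TCD(K,N)$ on the non-smooth spaces of Kunzinger--S\"amann \cite{KS}. Braun--Ohta \cite{BO} then showed that Finsler spacetimes can satisfy $\TCD(K,N)$ as well, and asked for a supplementary condition from which genuinely Lorentzian properties would follow. A candidate, a parallelogram law called \emph{infinitesimal Minkowskianity}, was proposed by Beran et al.\ \cite{Octet}.

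The model for this program is the condition $\RCD(K,N)$ in positive signature \cite{AGS,Gi15}. Its main justification is its structure theory. Extending results of Cheeger--Colding \cite{CC} and Colding--Naber \cite{CN} for limit spaces, Mondino--Naber \cite{MN} proved that $\RCD(K,N)$ spaces are rectifiable with Euclidean tangent cones almost everywhere, and Bru\`e--Semola \cite{BS} proved that their dimension is constant. The reference measure is absolutely continuous in the charts \cite{DMR,GP,KM}. Such spaces are thus Riemannian manifolds in a measure-theoretic sense.

The Lorentzian theory has developed a first-order calculus and a d'Alembert comparison theorem \cite{Octet}, and it is consistent with continuous metrics on manifolds \cite{Ry}. Blow-ups of generalized cones and doubling properties of diamonds have been studied in \cite{Ke} and \cite{CGS}, respectively. To our knowledge, however, no result produces coordinates, or recovers Minkowski space as a tangent, from the synthetic conditions. The Riemannian route passes through the heat flow, the Bochner inequality, and Gigli's splitting theorem \cite{Gi13}, none of which transfers directly.

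This paper provides such a structure theorem (Theorem~\ref{th:main}). Let $(M,\met,l,\meas)$ be a connected, globally hyperbolic, infinitesimally Minkowskian $\TCD(K,N)$ space with time separation $l$, and assume it is \emph{uniformly regular}. We show that there is a single integer $n\le N$ such that almost all of $M$ is covered by bi-Lipschitz charts $\varphi$ into $\R^n$, in which $\meas$ is absolutely continuous. At almost every point $x$ there is a Lorentzian scalar product on $\R^n$ whose length function $F_x$ satisfies
\[
\sup_{y,z\in B_r(x)}\big|\max\{l(y,z),0\}-F_x\big(\varphi(z)-\varphi(y)\big)\big|=o(r)\qquad\text{as }r\to0.
\]
In other words, the equivalence principle holds almost everywhere.

Uniform regularity (Definition~\ref{df:regular}) links $l$ with the auxiliary metric $\met$. It asks that, away from the light cone and uniformly in the scale, $l$ be Lipschitz and grow at a definite rate along causal curves. It holds for smooth Finsler spacetimes, and for the product of a time axis with \emph{any} proper geodesic space, however fractal. It is nevertheless an additional hypothesis, and we do not prove the theorem without it.

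Our second contribution is the regularity result behind the structure theorem. Theorem~\ref{th:short} states that optimal transports with bounded densities are bi-Lipschitz between any two interior times, outside a set of arbitrarily small measure. This is a synthetic form of the Monge--Mather shortening estimate used in \cite{Mc}. To prove it, we perform one step of a minimizing movement scheme \cite{JKO} in the frame that moves with the transport. Convexity of the entropy then shows that the transport almost preserves functions of finite energy. This may be compared with the invariance of the Dirichlet energy under the Busemann flow in \cite{Gi13}. Deducing constancy of the dimension from Lusin-type regularity of flows is the idea of \cite{BS}, which goes back to \cite{CDL}. Here the flows also yield the charts, so that no splitting theorem and no second-order calculus are needed.

The paper proceeds as follows. Section~\ref{sc:pre} fixes the setting and proves a Poincar\'e inequality. In Section~\ref{sc:tensor} we construct the metric tensor and compute the velocities of geodesics. Section~\ref{sc:short} contains the shortening principle, and Section~\ref{sc:rect} derives the structure theorem from it.

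\section{Metric measure spacetimes}\label{sc:pre}

\subsection{Preliminaries}

Let $(M,\met)$ be a connected proper metric space, $\meas$ a Radon measure with full support, and $l\colon M\times M\longrightarrow\{-\infty\}\cup[0,\infty)$ a time separation. We write $x\le y$ if $l(x,y)\ge0$ and $x\ll y$ if $l(x,y)>0$, and set $l_+:=\max\{l,0\}$. As in \cite{Br}, we assume throughout that $M$ is a causally closed, $\mathcal K$-globally hyperbolic, regular Lorentzian geodesic space; we then simply call it \emph{globally hyperbolic}.

Apart from Theorem~\ref{th:good} below, we only use the following consequences. The relation $\le$ is a closed partial order, $l_+$ is continuous, and causal diamonds are compact. Every point has nonempty chronological past and future. Any $x\ll y$ are joined by a \emph{geodesic}, by which we mean a continuous curve $\gamma\colon[0,1]\longrightarrow M$ with $l(\gamma_s,\gamma_{s'})=(s'-s)\,l(\gamma)$ for $s<s'$, where $l(\gamma):=l(\gamma_0,\gamma_1)>0$.

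Fix $q\in(0,1)$, and let $p<0$ be its dual exponent. For $t>0$ set
\[
c_t(x,y):=-q^{-1}\,t^{1-q}\,l(x,y)^q\quad\text{if }x\le y,\qquad c_t(x,y):=+\infty\quad\text{otherwise}.
\]
This cost is lower semi-continuous, and $c_{t+t'}(x,z)\le c_t(x,y)+c_{t'}(y,z)$. If $x\ll z$, equality forces $l(x,y)/t=l(y,z)/t'=l(x,z)/(t+t')$.

For a probability measure $\pi$ on geodesics, $\mu_s$ denotes the law of $\gamma_s$. We call $\pi$ \emph{optimal} if the law of $(\gamma_0,\gamma_1)$ is a $c_1$-optimal coupling. A pair $(\mu_0,\mu_1)$ of compactly supported probability measures with bounded densities is \emph{chronological} if $\supp\mu_0\times\supp\mu_1\subset\{l>0\}$.

We assume the weak entropic condition $\wTCD^e_q(K,N)$ of \cite{CM}, which is implied by $\TCD^e_q(K,N)$. Here $N\in[1,\infty)$, and we may take $K<0$. For a chronological pair, the condition provides an optimal $\pi$ with
\[
\e^{-\Ent(\mu_s)/N}\ge\frac{\sinh((1-s)\vartheta)}{\sinh\vartheta}\,\e^{-\Ent(\mu_0)/N}+\frac{\sinh(s\vartheta)}{\sinh\vartheta}\,\e^{-\Ent(\mu_1)/N}.
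\]
In this formula $\Ent$ is the Boltzmann--Shannon entropy relative to $\meas$, $\vartheta:=\theta\sqrt{-K/N}$, and $\theta$ is the maximum of $l$ on $\supp\mu_0\times\supp\mu_1$. Using the concavity of the logarithm, or dropping the last term, we obtain
\begin{align}
\Ent(\mu_s)&\le(1-s)\,\Ent(\mu_0)+s\,\Ent(\mu_1)+C\,s\,\theta^2,\label{eq:convex}\\
\Ent(\mu_s)&\le\Ent(\mu_0)-N\log(1-s)+C\,s\,\theta.\label{eq:mcp}
\end{align}

\begin{theorem}[Good geodesics {\cite[Theorem~1.2]{Br}}]\label{th:good}
Every chronological pair $(\rho_0\,\meas,\rho_1\,\meas)$ is joined by an optimal $\pi$ such that, for all $s$,
\[
\mu_s\le\e^{\theta\sqrt{-KN}/2}\max\{\|\rho_0\|_\infty,\|\rho_1\|_\infty\}\,\meas.
\]
\end{theorem}

By a \emph{geodesic plan} we mean an optimal $\pi$ joining a chronological pair such that $\mu_s\le D\,\meas$ for some $D$ and all $s$.

Next we recall the calculus of \cite{Octet}. A function $f$ is \emph{causal} if it is non-decreasing for $\le$. A \emph{test plan} is a probability measure on left-continuous causal paths whose time marginals are bounded by a fixed multiple of $\meas$. Geodesic plans are examples. The speed $|\dot\gamma_s|$ of a causal path is, for a.e.\ $s$, the common limit of $l(\gamma_s,\gamma_{s+h})/h$ and $l(\gamma_{s-h},\gamma_s)/h$ as $h\downarrow0$.

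A Borel function $G\ge0$ is a \emph{weak subslope} of $f$ if, for every test plan, $(f\circ\gamma)'(s)\ge G(\gamma_s)\,|\dot\gamma_s|$ for a.e.\ $(\gamma,s)$. There is a maximal one, denoted by $|\d f|$. It is positively homogeneous and superadditive in $f$. We assume that $M$ is \emph{infinitesimally Minkowskian}, that is, for all causal $f_1,f_2$,
\begin{equation}\label{eq:mink}
2\,|\d(f_1+f_2)|^2+2\,|\d f_1|^2=|\d f_2|^2+|\d(2f_1+f_2)|^2\qquad\meas\text{-a.e.}
\end{equation}
A bounded continuous causal function on an open set $W$ extends causally to $M$, by taking its supremum over $W\cap J^-(x)$, or its infimum over $W$ if this set is empty. Since $|\d f|$ on $W$ does not depend on the extension, these notions apply to locally defined functions.

\subsection{Uniform regularity}

We call a pair $(x,y)$ \emph{$\varepsilon$-timelike} if $l(x,y)\ge\varepsilon\,\met(x,y)>0$.

\begin{definition}[Uniform regularity]\label{df:regular}
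We say that $M$ is \emph{uniformly regular} if every point has a neighborhood in which the following holds. For each $\varepsilon>0$ there is $C\ge1$ such that, for every $\varepsilon$-timelike pair $(x,y)$ and all $x',y'$, with $\delta:=\met(x,x')+\met(y,y')$,
\begin{enumerate}[label=\textnormal{(R\arabic*)}]
\item $l(x',y')\ge l(x,y)-C\,\delta$ if $\delta\le l(x,y)/C$;
\item $l(x',y')\ge l(x,y)+C^{-1}\min\{\delta,l(x,y)\}$ if $x'\le x$ and $y\le y'$.
\end{enumerate}
\end{definition}

Exchanging the two pairs in (R1) and enlarging $C$, we may strengthen (R1) to $|l(x',y')-l(x,y)|\le C\,\delta$.

\begin{remark}
On a smooth Finsler spacetime with a Riemannian distance $\met$, both conditions are read off in normal coordinates. On $\R\times X$, where $X$ is a proper geodesic space, we have $l^2=T^2-D^2$ and $\met^2=T^2+D^2$ in terms of the temporal and spatial separations $T$ and $D$. Then (R1) is clear, and (R2) follows from $(T+a)^2-(D+a)^2=l^2+2a\,(T-D)$. Thus uniform regularity by itself places no restriction on the geometry of $X$.
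\end{remark}

From now on $M$ is assumed to be uniformly regular. Our arguments are symmetric under time reversal, and we use time-reversed statements freely.

\begin{lemma}[Local properties]\label{le:local}
Every point has a relatively compact, causally convex open neighborhood $U$ with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item There is a Lipschitz function $\tau$ on $U$ such that $\tau(y)-\tau(x)\ge l(x,y)+\met(x,y)$ whenever $x\le y$.
\item A geodesic $\gamma$ joining an $\varepsilon$-timelike pair in $U$ is $C_\varepsilon\,l(\gamma)$-Lipschitz.
\item For $x$ in a compact subset of $U$ and small $r>0$, there is $y$ with $l(x,y)=r$ and $\met(x,y)\le C\,r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a small chronological diamond around the given point, and let $\tau$ be a large multiple of $l(o,\cdot)$ for a nearby point $o$ in its past. Then (i) follows from (R1), (R2), and the reverse triangle inequality.

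In (ii), the pairs $(\gamma_0,\gamma_s)$ with $s\ge1/3$ are uniformly timelike, because $\met(\gamma_0,\gamma_s)\le\tau(\gamma_1)-\tau(\gamma_0)$. So (R2) gives $\met(\gamma_s,\gamma_{s'})\le C_\varepsilon\,(s'-s)\,l(\gamma)$ for $s'>s$ close to $s$. The range $s\le2/3$ is symmetric. For (iii), follow a geodesic towards a fixed point in the future.
\end{proof}

Until the proof of Theorem~\ref{th:main}, everything takes place in such a set $U$. Balls are small and centered in a fixed compact subset of $U$. The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Doubling and the Poincar\'e inequality}

\begin{lemma}[Measure contraction]\label{le:mcp}
Let $X,Y\subset U$ be compact with $X\times Y\subset\{l>0\}$, let $k\in C(Y)$, and let $s\in(0,1)$. Denote by $Z$ the set of points $\gamma_s$, where $\gamma$ is a geodesic from $X$ to $Y$ such that $\gamma_1$ minimizes $c_1(\gamma_0,\cdot)+k$ on $Y$. Then $\meas[Z]\ge(1-s)^N\,\e^{-Cs}\,\meas[X]$.
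\end{lemma}

\begin{proof}
Let $\mu_0$ be uniform on $X$, and let $\mu_1$ be its image under a Borel selection of minimizers. Approximate $\mu_1$ by measures with bounded densities supported in shrinking neighborhoods of $Y$, and apply \eqref{eq:mcp}. The geodesics involved are equi-Lipschitz, so a subsequence of the plans converges to an optimal plan from $\mu_0$ to $\mu_1$. By duality, its marginal $\mu_s$ is concentrated on the compact set $Z$. The claim follows from the lower semi-continuity of $\Ent$ and $\Ent(\mu_s)\ge-\log\meas[Z]$.
\end{proof}

The next result follows Rajala's argument \cite{Ra}. We write $(u)_B$ for the mean of $u$ on $B$ and $\Lip u$ for its pointwise upper Lipschitz constant.

\begin{proposition}[Poincar\'e inequality]\label{pr:PI}
There are $C,\lambda\ge1$ such that every small ball $B=B_r(x)$ satisfies $\meas[2B]\le C\,\meas[B]$ and $\meas[B]\ge r^N/C$, and every Lipschitz function $u$ satisfies
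\begin{equation}\label{eq:PI}
\int_B|u-(u)_B|\,\d\meas\le C\,r\int_{\lambda B}\Lip u\,\d\meas.
\end{equation}
\end{proposition}

\begin{proof}
Take $y$ as in Lemma~\ref{le:local}(iii) with $l(x,y)$ a large fixed multiple of $r$, and set $B':=B_r(y)$. By (R1), all pairs in $\overline{2B}\times\overline{B'}$ are uniformly timelike with $l\ge r$, so the geodesics joining them are $Cr$-Lipschitz. Lemma~\ref{le:mcp} with $Y=\{y\}$ and a fixed $s$ close to $1$ gives $\meas[B']\ge c\,\meas[2B]$. Its time reversal gives $\meas[B]\ge c\,\meas[B']$. Contracting a ball of fixed size towards $x$ gives $\meas[B]\ge c\,r^N$.

Let $A^\pm$ be the subsets of $B$ where $u$ is at least, respectively at most, its median on $B$. Let $\pi^\pm$ be the plans of Theorem~\ref{th:good} from the uniform measure on $A^\pm$ to that on $B'$. Their marginals are at most $C\,\meas/\meas[B]$ and are concentrated in some $\lambda B$. Moreover,
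\begin{equation}\label{eq:PIplan}
\frac{1}{2\,\meas[B]}\int_B|u-(u)_B|\,\d\meas\le(u)_{A^+}-(u)_{A^-}\le\sum_\pm\iint_0^1|(u\circ\gamma)'|\,\d s\,\d\pi^\pm.
\end{equation}
Since $|(u\circ\gamma)'(s)|\le C\,r\Lip u(\gamma_s)$, this proves \eqref{eq:PI}.
\end{proof}

Consequently, Cheeger's differentiation theorem \cite{Ch} applies (see \cite{Kei} for its local form). Up to a null set, $U$ is a countable disjoint union of Borel sets $U_i$ carrying Lipschitz maps $\varphi=\varphi_i\colon M\longrightarrow\R^{n_i}$, where $\sup_in_i<\infty$. For every Lipschitz $u$ and a.e.\ $x\in U_i$, there is a unique covector $\d u(x)$ with
\[
u(y)-u(x)=\d u(x)\big(\varphi(y)-\varphi(x)\big)+o\big(\met(x,y)\big).
\]
Furthermore, $\|\xi\|:=\Lip(\xi\circ\varphi)(x)$ is a norm on covectors, and $\Lip u=\|\d u\|$ a.e. At this stage $\varphi$ may be far from injective.

\section{The metric tensor}\label{sc:tensor}

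\subsection{Construction}

The following lemma is an infinitesimal version of the Sobolev-to-steepness property of \cite{Octet}.

\begin{lemma}[From plans to points]\label{le:steep}
Let $u$ be Lipschitz and let $G$ be an extended real-valued Borel function, both defined on an open subset of $U$. Assume that $(u\circ\gamma)'(s)\ge G(\gamma_s)\,l(\gamma)$ for a.e.\ $(\gamma,s)$, for every geodesic plan in this set. Then for a.e.\ $x$, every real $G_0<G(x)$, and every $\varepsilon>0$,
\[
u(z)-u(y)\ge G_0\,l(y,z)-o(r)
\]
uniformly over $y,z\in B_r(x)$ with $l(y,z)\ge\varepsilon\,r$.
\end{lemma}

\begin{proof}
We may assume that $x$ is a density point of $\{G>G_0\}$. For small $\delta>0$, join the uniform measures on $B_{\delta r}(y)$ and $B_{\delta r}(z)$ by Theorem~\ref{th:good}. The geodesics stay in $B_{Cr}(x)$, are $C_\varepsilon r$-Lipschitz, and have length $l(y,z)+O(\delta r)$. The marginals are at most $C_\delta\,\meas/\meas[B_r(x)]$. Hence the mean time spent in $\{G\le G_0\}$ tends to zero with $r$. Integrate $(u\circ\gamma)'$, then let $r\to0$ and $\delta\to0$.
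\end{proof}

Together with Lemma~\ref{le:local}(iii), this shows that $|\d f|$ is finite for Lipschitz causal $f$, and that $1\le|\d\tau|\le C$.

\begin{proposition}[The metric tensor]\label{pr:tensor}
There is a Borel field $g$ of symmetric bilinear forms on covectors such that $|\d f|^2=g(\d f,\d f)$ a.e.\ for every locally defined Lipschitz causal function $f$. The quadratic form
\[
|\xi|_\tau^2:=2\,\frac{g(\xi,\d\tau)^2}{g(\d\tau,\d\tau)}-g(\xi,\xi)
\]
is positive semi-definite, and $|\xi|_\tau\le C\,\|\xi\|$.
\end{proposition}

\begin{proof}
Let $f_1,f_2,f_3$ be Lipschitz and causal on $U$. By \eqref{eq:mink}, the function $|\d(a_1f_1+a_2f_2+a_3f_3)|^2$ of $a\in\N_0^3$ has constant second differences in each variable. It is therefore a polynomial, and by homogeneity a quadratic form. Hence, as observed in \cite{Octet}, polarization defines a positively bilinear pairing $\langle\cdot,\cdot\rangle$ with $\langle f_1,f_2\rangle\ge|\d f_1|\,|\d f_2|$. If $u$ is $L$-Lipschitz, then $L\tau\pm u$ are causal. So the pairing extends bilinearly to all Lipschitz functions.

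Along a causal path in $U$ we have $|(u\circ\gamma)'|\le\Lip u(\gamma)\,(\tau\circ\gamma)'$ a.e. Let $f-\delta\tau$ be causal for some $\delta>0$, and let $j$ be large. Then $|\d(jf+\varepsilon\tau\pm u)|\ge|\d(jf)|$ a.e.\ on $\{\Lip u\le\varepsilon\}$. Squaring, dividing by $j$, and letting $j\to\infty$ yields
\begin{equation}\label{eq:local}
|\langle f,u\rangle|\le\Lip u\cdot\langle f,\tau\rangle\qquad\text{a.e.}
\end{equation}
Every Lipschitz function is a difference of two such $f$. Applying \eqref{eq:local} to $u-\xi\circ\varphi$ for rational $\xi$, and using symmetry, we get $\langle u,v\rangle=g(\d u,\d v)$, where $g$ has the entries $\langle\varphi^\alpha,\varphi^\beta\rangle$.

If $f$ is only causal on a smaller open set, then $|\d(f+j\tau)|^2$ is a quadratic polynomial in $j\in\N_0$. It agrees with $g(\d f+j\,\d\tau,\d f+j\,\d\tau)$ for large $j$, hence also for $j=0$.

The inequality $\langle f,\tau\rangle\ge|\d f|\,|\d\tau|$ for $f=j\tau+\xi\circ\varphi$ shows that $g\le0$ on the orthogonal complement of $\d\tau$. This is the semi-definiteness of $|\cdot|_\tau^2$. By \eqref{eq:local}, $|g(\xi,\d\tau)|\le C\,\|\xi\|$. Finally, for rational $\xi$, almost all of $U_i$ splits into countably many Borel sets, on each of which $\xi\circ\varphi$ is $L$-Lipschitz for some $L\le2\,\|\xi\|$. For an $L$-Lipschitz extension $u$ from such a set, adding the inequalities $|\d(L\tau\pm u)|^2\ge0$ gives $-g(\xi,\xi)\le C\,\|\xi\|^2$ there.
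\end{proof}

For a \emph{future timelike} covector $\xi$, meaning $g(\xi,\xi)>0$ and $g(\xi,\d\tau)>0$, we set
\[
|\xi|:=\sqrt{g(\xi,\xi)},\qquad V(\xi):=|\xi|^{p-2}\,g(\xi,\cdot).
\]
The vector $V(\xi)$ is the derivative of the Hamiltonian $|\xi|^p/p$.

\subsection{Potentials and velocities}

We call a function $\psi$ on an open subset of $U$ \emph{$\Lambda$-admissible} if, near each point, $\psi$ is $\Lambda$-Lipschitz and $\Lambda\psi-\tau$ is causal. In this case $\d\psi$ is future timelike with $\|\d\psi\|\le\Lambda$ and $|\d\psi|\ge1/\Lambda$. By (R1) and (R2), $c_t(\cdot,y)$ and $-c_t(x,\cdot)$ are admissible near uniformly timelike pairs with $l$ comparable to $t$. The constant does not depend on $t$. Admissibility is inherited by minima and maxima of families which are admissible on common neighborhoods.

The next lemma is a pointwise form of the metric Brenier--McCann theorem of \cite{Octet}.

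\begin{lemma}[Initial velocities]\label{le:velocity}
Let $\psi$ be admissible and $u$ Lipschitz. Then a.e.\ $x$ has the following property. If $\gamma$ is a geodesic starting at $x$, and $\psi-c_t(\cdot,\gamma_1)$ has a local maximum at $x$ for some $t>0$, then
\[
l(\gamma)=t\,|\d\psi|^{p-1},\qquad\lim_{s\downarrow0}\frac{u(\gamma_s)-u(x)}{s}=t\,\d u\big(V(\d\psi)\big).
\]
\end{lemma}

\begin{proof}
Set $\alpha:=(l(\gamma)/t)^{q-1}$. For $x'\ll x$ close to $x$,
\[
\psi(x)-\psi(x')\ge c_t(x,\gamma_1)-c_t(x',\gamma_1)\ge\big(\alpha-o(1)\big)\,l(x',x).
\]
The lower limit of $(\psi(x)-\psi(x'))/l(x',x)$ as $x'\to x$ is a weak subslope of $\psi$. Hence $|\d\psi|(x)\ge\alpha$, outside a null set independent of $\gamma$. On the other hand,
\[
\psi(\gamma_s)-\psi(x)\le c_t(\gamma_s,\gamma_1)-c_t(x,\gamma_1)=\alpha\,s\,l(\gamma)+o(s).
\]
For small rational $a$ of either sign, $\psi+au$ is locally causal. So Lemma~\ref{le:steep} gives
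\[
a\,\big(u(\gamma_s)-u(x)\big)\ge\big(|\d\psi+a\,\d u|-\alpha\big)\,s\,l(\gamma)-o(s).
\]
Taking $a=0$ yields $\alpha=|\d\psi|$, which is the first claim. Dividing by $as$ and letting $s\to0$, then $a\to0^\pm$, yields the second.
\end{proof}

Let $\pi$ be a geodesic plan, and let $X$ and $Y$ be the supports of $\mu_0$ and $\mu_1$. Kantorovich duality provides continuous functions with $k_0(x)\le c_1(x,y)+k_1(y)$ on $X\times Y$, with equality at the endpoints of every $\gamma\in\supp\pi$. For $s\in(0,1)$ set
\[
\psi_s(z):=\min_{y\in Y}\big(c_{1-s}(z,y)+k_1(y)\big),\qquad\bar\psi_s(z):=\max_{x\in X}\big(k_0(x)-c_s(x,z)\big).
\]
Then $\bar\psi_s\le\psi_s$, and $\gamma_s\in S_s:=\{\bar\psi_s=\psi_s\}$ for every $\gamma\in\supp\pi$.

\begin{lemma}[Regularity of potentials]\label{le:potential}
Let $\gamma\in\supp\pi$ and $s_0\in(0,1)$. There are an open interval $I\ni s_0$, a ball $O$ around $\gamma_{s_0}$, and $\Lambda$ such that $\psi_s$ and $\bar\psi_s$ are $\Lambda$-admissible on $O$ for all $s\in I$. On $I\times O$, the minimum defining $\psi_s$ is attained in a compact set $Y'$ with $\overline O\times Y'\subset\{l>0\}$, and symmetrically for $\bar\psi_s$.
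\end{lemma}

\begin{proof}
If $y$ attains the minimum defining $\psi_{s_0}(\gamma_{s_0})$, then
\[
c_{s_0}(\gamma_0,\gamma_{s_0})+c_{1-s_0}(\gamma_{s_0},y)+k_1(y)=k_0(\gamma_0)\le c_1(\gamma_0,y)+k_1(y).
\]
Thus $l(\gamma_{s_0},y)=(1-s_0)\,l(\gamma_0,y)$, which is bounded away from zero. The cost is lower semi-continuous, and continuous on $\{l>0\}$. So the minimizers for nearby $(s,z)$ stay in a compact subset of $I^+(\gamma_{s_0})$. Now apply (R1) and (R2). The function $\bar\psi_s$ is treated symmetrically.
\end{proof}

By Lemma~\ref{le:velocity}, for every geodesic plan, every Lipschitz $u$, and a.e.\ $(\gamma,s)$,
\begin{equation}\label{eq:velocity}
(u\circ\gamma)'(s)=l(\gamma)\,g\bigg(\d u,\frac{\d\psi_s}{|\d\psi_s|}\bigg)(\gamma_s).
\end{equation}

\begin{proposition}[Signature and ellipticity]\label{pr:elliptic}
Almost everywhere, $g$ has signature $(+,-,\dots,-)$ and $c\,\|\xi\|\le|\xi|_\tau\le C\,\|\xi\|$. If $\xi$ and $\zeta$ are the differentials of two $\Lambda$-admissible functions, then for every covector $\eta$,
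\begin{equation}\label{eq:elliptic}
\begin{split}
-(\xi-\zeta)\big(V(\xi)-V(\zeta)\big)&\ge c_\Lambda\,\|\xi-\zeta\|^2,\\
\big|\eta\big(V(\xi)-V(\zeta)\big)\big|&\le C_\Lambda\,\|\eta\|\,\|\xi-\zeta\|.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Consider the plans in \eqref{eq:PIplan}. By \eqref{eq:velocity} with $u=\tau$, the unit covectors $\d\psi_s/|\d\psi_s|$ are uniformly bounded for $|\cdot|_\tau$. Since $|g(\xi,\zeta)|\le|\xi|_\tau\,|\zeta|_\tau$, we get $|(u\circ\gamma)'|\le C\,r\,|\d u|_\tau$. Thus \eqref{eq:PI} holds with $|\d u|_\tau$ in place of $\Lip u$. The usual telescoping argument at Lebesgue points gives $\Lip u\le C\,|\d u|_\tau$ a.e. Hence $|\cdot|_\tau$ is a norm equivalent to $\|\cdot\|$, and $g$ is Lorentzian.

In an orthonormal frame starting with $\d\tau/|\d\tau|$, the covectors $\xi$ and $\zeta$ lie in a fixed compact convex subset of the open future cone. There the Hessian of $|\xi|^p/p$ is bounded and uniformly negative definite, which gives \eqref{eq:elliptic}.
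\end{proof}

\section{Regularity of geodesics of probability measures}\label{sc:short}

Fix a geodesic plan, and let $I$ and $O$ be as in Lemma~\ref{le:potential}. We write $O=B_{5\varrho}$, and $B_{j\varrho}$ for the concentric balls. Let $s,s+t\in I$, where $t>0$ is small. In this section, constants may depend on the plan and on $O$, but never on $s$ or $t$.

\subsection{A d'Alembert inequality}

On $O\times O$ we consider the \emph{excess}
\[
e(x,y):=c_t(x,y)+\psi_{s+t}(y)-\psi_s(x)\ge0.
\]
There is $c_0>0$ such that
\begin{equation}\label{eq:control}
e(x,y)\le c_0\,t\qquad\Longrightarrow\qquad l(x,y)\ge c\,t\quad\text{and}\quad\met(x,y)\le C\,t.
\end{equation}
Indeed, $|\psi_{s+t}-\psi_s|\le Ct$ and (R2) give $e\ge-C\,t^{1-q}\,\met^q+c\,\met-C\,t$, which bounds $\met$. Testing the minimum in $\psi_s(x)$ with a minimizer for $\psi_{s+t}(y)$ gives $e\ge c_t(x,y)+2c_0\,t$, which bounds $l$ from below.

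Lemma~\ref{le:mcp}, applied with the target set $Y'$, shows that the points having zero excess with some point of a compact set $A\subset\overline B_{4\varrho}$ fill a set of measure at least $\meas[A]/\kappa$. Here $\kappa:=1+Ct$. By Strassen's marriage theorem \cite{St}, there is a measure $\Pi$ on $\{e=0\}$ whose first marginal is $\meas|_{\overline B_{4\varrho}}$ and whose second marginal is at most $\kappa\,\meas$.

\begin{lemma}[Entropy inequality]\label{le:entropy}
Let $X_0,X_1\subset O$ be compact, and let $\psi,\psi'$ be continuous functions with $\psi(x)\le c_t(x,y)+\psi'(y)$ on $X_0\times X_1$. Let $\sigma$ be a measure on $X_0\times X_1$ whose marginals have bounded densities $\rho_0,\rho_1$. Assume that it is concentrated on pairs which realize equality and satisfy the conclusion of \eqref{eq:control}.

Suppose $\psi$ is admissible in the interior of $X_0$. Let $\chi\ge0$ be Lipschitz with compact support in this interior, and let $\rho_0$ be bounded away from zero on $\{\chi>0\}$. Then
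\begin{equation}\label{eq:forward}
t\int\d\chi\big(V(\d\psi)\big)\,\d\meas\le\int\frac{\chi(x)}{\rho_0(x)}\log\frac{\rho_1(y)}{\rho_0(x)}\,\d\sigma+C\,t^2\int\chi\,\d\meas.
\end{equation}
Under the time-reversed hypotheses on $\psi'$ and $\chi$,
\begin{equation}\label{eq:backward}
-t\int\d\chi\big(V(\d\psi')\big)\,\d\meas\le\int\frac{\chi(y)}{\rho_1(y)}\log\frac{\rho_0(x)}{\rho_1(y)}\,\d\sigma+C\,t^2\int\chi\,\d\meas.
\end{equation}
\end{lemma}

\begin{proof}
By a partition of unity, we may assume that the diameter of $\supp\chi$ is much smaller than $t$. Approximating $\chi$ by $(\sqrt{\chi+\varepsilon^2}-\varepsilon)^2$, we may also assume that $\chi=\theta^2$ with $\theta\ge0$ Lipschitz, and that $\int\chi\,\d\meas=1$.

Let $\mu_0=\chi\,\meas$ and $\mu_1$ be the marginals of $(\chi/\rho_0)(x)\,\sigma$. By (R1), this is a chronological pair with $l\le Ct$ on the product of its supports. The density of $\mu_1$ is $\rho_1$ times the conditional expectation of $(\chi/\rho_0)(x)$ given $y$. By Jensen's inequality, $\Ent(\mu_1)-\Ent(\mu_0)$ is therefore at most the first term on the right-hand side of \eqref{eq:forward}.

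Let $\pi'$ be an optimal plan from $\mu_0$ to $\mu_1$ satisfying \eqref{eq:convex}, with marginals $\mu_r$. By duality, its endpoints realize equality in $\psi\le c_t+\psi'$, so Lemma~\ref{le:velocity} applies to $\pi'$-a.e.\ geodesic. Choose $a$ so large that $\theta(\gamma_r)+ar\ge\theta(\gamma_0)$ for $\pi'$-a.e.\ $\gamma$ and all $r$. Jensen's inequality gives
\[
\Ent(\mu_r)-\Ent(\mu_0)\ge2\int\log\frac{\theta(\gamma_r)+ar}{\theta(\gamma_0)}\,\d\pi'-\log\int_U(\theta+ar)^2\,\d\meas.
\]
Divide by $r$ and apply Fatou's lemma as $r\downarrow0$. The lower limit is at least
\[
2\int\big[t\,\d\theta\big(V(\d\psi)\big)+a\big]\,\theta\,\d\meas-2a\int\theta\,\d\meas=t\int\d\chi\big(V(\d\psi)\big)\,\d\meas.
\]
Comparing with \eqref{eq:convex} proves \eqref{eq:forward}. Time reversal gives \eqref{eq:backward}.
\end{proof}

The first assertion of the next lemma is a form of the d'Alembert comparison theorem of \cite{Octet}.

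\begin{lemma}[D'Alembert measures]\label{le:nu}
There is $C_0$ such that, for every $s\in I$, the formulas
\begin{align*}
\int\chi\,\d\nu_s&=\int\big[C_0\,\chi-\d\chi\big(V(\d\psi_s)\big)\big]\,\d\meas,\\
\int\chi\,\d\bar\nu_s&=\int\big[C_0\,\chi+\d\chi\big(V(\d\bar\psi_s)\big)\big]\,\d\meas
\end{align*}
define nonnegative Radon measures on $B_{4\varrho}$. On $S_s$ we have $\nu_s+\bar\nu_s\le2C_0\,\meas$.
\end{lemma}

\begin{proof}
Nonnegativity follows from \eqref{eq:forward} with $\sigma=\Pi$, and from its time reversal. Set $w:=\psi_s-\bar\psi_s\ge0$ and $W:=V(\d\psi_s)-V(\d\bar\psi_s)$, so that $\d w(W)\le0$. For $\chi\ge0$ and $\theta_\delta:=(1-w/\delta)_+$ we find
\[
\int\chi\,\theta_\delta\,\d(\nu_s+\bar\nu_s)\le\int\theta_\delta\,\big[2C_0\,\chi-\d\chi(W)\big]\,\d\meas.
\]
Let $\delta\to0$, and note that $W=0$ a.e.\ on $S_s$.
\end{proof}

\subsection{Transport maps}

Let $Z$ be the set of pairs $(x,y)\in(S_s\cap B_\varrho)\times(S_{s+t}\cap B_\varrho)$ with $e(x,y)=0$. On $Z$, the excess formed with $\bar\psi$ vanishes too, so the situation is symmetric under time reversal. The use of $\log2$ below is borrowed from Rajala--Sturm \cite{RS}.

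\begin{lemma}[Existence of maps]\label{le:map}
Let $t$ be small, and let $\sigma$ be a measure on $Z$ whose marginals have bounded densities $\rho_0,\rho_1$. Then $\sigma$ is concentrated on the graph of a Borel bijection $\Phi\colon E\longrightarrow E'$ such that
\begin{equation}\label{eq:jacobian}
\e^{-Ct}\,\meas|_{E'}\le\Phi_\sharp(\meas|_E)\le\e^{Ct}\,\meas|_{E'}.
\end{equation}
\end{lemma}

\begin{proof}
Write $|\sigma|$ for the total mass, and $H(\sigma):=\int\log(\rho_1(y)/\rho_0(x))\,\d\sigma$. We claim that
\begin{equation}\label{eq:balance}
|H(\sigma)|\le C\,t\,|\sigma|.
\end{equation}
Apply \eqref{eq:forward} to $\sigma+\delta\,\Pi$, whose marginal densities we call $\rho_0^\delta,\rho_1^\delta$. Let $G(x)$ be the conditional expectation of $\log(\rho_1^\delta(y)/\rho_0^\delta(x))$ given $x$. Since $\chi$ is arbitrary, $G\,\meas\ge-t\,\nu_s-Ct^2\,\meas$ on $B_{4\varrho}$. By Lemma~\ref{le:nu}, $G\ge-Ct$ a.e.\ on $S_s\cap B_\varrho$. Integrate this against $\rho_0^\delta\,\meas$ and let $\delta\to0$. The contribution of $\delta\,\Pi$ is at most $C\delta\log(C/\delta)$, so $H(\sigma)\ge-Ct\,|\sigma|$. Time reversal completes the proof of \eqref{eq:balance}.

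If $\sigma$ is not induced by a map, there are nonzero $\sigma_1,\sigma_2\le\sigma$ with equal first marginals and mutually singular second marginals. Then
\[
H(\sigma_1+\sigma_2)=H(\sigma_1)+H(\sigma_2)-2\,|\sigma_1|\log2,
\]
which contradicts \eqref{eq:balance} for small $t$. By symmetry the map is essentially injective, and we may take $E\subset\{\rho_0>0\}$ and $E'\subset\{\rho_1>0\}$ of full measure in these sets. Applying \eqref{eq:balance} to all restrictions of $\sigma$ gives $|\log(\rho_1\circ\Phi/\rho_0)|\le Ct$ a.e.\ on $E$. This is \eqref{eq:jacobian}.
\end{proof}

\subsection{Transport of functions of finite energy}

Fix $\Phi\colon E\longrightarrow E'$ as in Lemma~\ref{le:map}. For a function $u$, let $\Phi_*u$ be $u\circ\Phi^{-1}$ on $E'$ and zero elsewhere. We collect all error terms in the measures
\[
\omega:=t\,(\meas+\nu_s)+\meas|_{O\setminus E},\qquad\bar\omega:=t\,(\meas+\bar\nu_{s+t})+\meas|_{O\setminus E'}.
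\]
The following estimate is the core of the paper.

\begin{proposition}[Transport of energy]\label{pr:transfer}
Let $0<r\le c\sqrt t$, and let $u\colon M\longrightarrow[0,1]$ be Lipschitz with support in $B_{3\varrho/2}$. Set
\[
\EE:=r^2\int\|\d u\|^2\,\d\meas+t^{-1}\,\omega[\{u>0\}].
\]
Then there is a Lipschitz function $v\ge0$ with compact support in $B_{3\varrho}$ such that
\[
r^2\int\|\d v\|^2\,\d\meas\le C\,\EE,\qquad\|v-\Phi_*u\|_{L^1(\meas)}\le C\sqrt t\,\EE.
\]
The same holds for $\Phi^{-1}$, with $\bar\omega$ in place of $\omega$.
\end{proposition}

\begin{proof}
Dividing by $4$, we assume $u\le1/4$. Put $h:=r^2\le c_0t/3$, $X_0:=\overline B_{2\varrho}$, and $X_1:=\overline B_{3\varrho}$. We restrict $\Pi$ to $X_0\times X_1$; its first marginal is then $\meas|_{X_0}$. The proof has four steps.

\step{1}
We first define $v$ by a variational problem. By \eqref{eq:control}, the function $\tilde e:=\min\{e/h,2\}$ is continuous on $X_0\times X_1$. For $0\le v\in C(X_1)$ set
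\begin{gather*}
Tv(x):=\min_{y\in X_1}\big(\tilde e(x,y)+v(y)\big),\\
\mathcal J(v):=\int_{X_0}Tv\,(1+u)\,\d\meas-\kappa\int_{X_1}\Big(v+\frac{v^2}{2}\Big)\,\d\meas.
\end{gather*}
Since $Tv(x)\le v(y)$ for $\Pi$-a.e.\ $(x,y)$, every non-decreasing $G\ge0$ satisfies
\begin{equation}\label{eq:monotone}
\int_{X_0}G(Tv)\,\d\meas\le\kappa\int_{X_1}G(v)\,\d\meas.
\end{equation}
We have $T\min\{v,1\}=\min\{Tv,1\}$. So \eqref{eq:monotone} with $G(z)=(z-1)_+$ shows that truncation at $1$ does not decrease $\mathcal J$. Nor does replacing $v$ by
\[
\hat v(y):=\max\Big\{0,\max_{x\in X_0}\big(Tv(x)-\tilde e(x,y)\big)\Big\},
\]
because $\hat v\le v$ and $T\hat v=Tv$. The functions $\hat v$ are equicontinuous. Hence $\mathcal J$ has a maximizer $v$ with $v=\hat v\le1$. Put $w:=Tv$.

The functions $\psi:=\psi_s+h\,w$ and $\psi':=\psi_{s+t}+h\,v$ satisfy
\begin{align*}
\psi(x)&=\min_{y\in X_1}\big(c_t(x,y)+\psi'(y)\big),\\
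\psi'(y)&=\max\Big\{\psi_{s+t}(y),\max_{x\in X_0}\big(\psi(x)-c_t(x,y)\big)\Big\}.
\end{align*}
Only pairs with $e\le2h$ are relevant in these formulas. By \eqref{eq:control}, $\psi$ and $\psi'$ are therefore admissible, with a constant independent of $t$, $h$, and $u$. Moreover, $v$ and $w$ are Lipschitz, and $v$ has compact support in $B_{3\varrho}$.

\step{2}
Let $\mathcal P$ be the compact convex set of measures on $\{w(x)=\tilde e(x,y)+v(y)\}$ with first marginal $(1+u)\,\meas|_{X_0}$. For continuous $\zeta\ge-v$, the derivative of $\mathcal J$ at $v$ in the direction $\zeta$ is
\[
\min_{\sigma\in\mathcal P}\int\zeta(y)\,\d\sigma-\kappa\int\zeta\,(1+v)\,\d\meas\le0.
\]
By the minimax theorem, a single $\sigma\in\mathcal P$ works for all such $\zeta$. Taking $\zeta\ge0$ and $\zeta=-v$, we see that its second marginal has a density
\[
\rho_1\le\kappa\,(1+v),\qquad\text{with equality on }\{v>0\}.
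\]
Lemma~\ref{le:entropy} applies to $\sigma$, $\psi$, and $\psi'$. On the support of $\sigma$ we abbreviate
\[
a:=u(x),\qquad b:=v(y),\qquad\bar b:=w(x)\ge b,\qquad\Delta:=\log\frac{1+a}{1+b},
\]
and we set $P:=\int b\,\Delta\,\d\sigma$.

The mass arriving in $\{v>0\}$ comes from $\{w>0\}$, and $\meas[\{w>0\}]\le\kappa\,\meas[\{v>0\}]$ by \eqref{eq:monotone}. Consequently,
\begin{equation}\label{eq:mass}
\kappa\int v\,\d\meas\le\int u\,\d\meas.
\end{equation}
For $G(z)=z\,(1+z)$, the inequality \eqref{eq:monotone} reads $\int G(\bar b)/(1+a)\,\d\sigma\le\int b\,\d\sigma$. Subtracting $\int G(b)/(1+a)\,\d\sigma$ gives
\begin{equation}\label{eq:excess}
\frac45\int(\bar b-b)\,\d\sigma\le\int b\,\big(1-\e^{-\Delta}\big)\,\d\sigma\le P.
\end{equation}
In particular, $P\ge0$.

\step{3}
We apply \eqref{eq:forward} with $\chi:=(1+u)\,(2u-w)_+\le3u$, and subtract the identity defining $\nu_s$. Writing $W:=V(\d\psi)-V(\d\psi_s)$ and using $\log\kappa\le Ct$, we get
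\[
\int(2a-\bar b)_+\,\Delta\,\d\sigma\le-t\int\d\chi(W)\,\d\meas+C\,t\int u\,\d(\meas+\nu_s).
\]
Since $\d\psi-\d\psi_s=h\,\d w$, the ellipticity \eqref{eq:elliptic} gives, a.e.\ on $\{w<2u\}$,
\[
-\d\chi(W)\le-c\,h\,\|\d w\|^2+C\,h\,\|\d u\|\,\|\d w\|\le C\,h\,\|\d u\|^2.
\]
Elsewhere $\d\chi=0$ a.e. Thus $\int(2a-\bar b)_+\,\Delta\,\d\sigma\le C\,t\,\EE$.

Now $\Delta$ has the sign of $a-b$. Hence $(2a-b)_+\,\Delta\ge a\,\Delta$ and $(a-b)\,\Delta\ge(a-b)^2/2$. Since also $\Delta\le1/4$,
\[
(2a-\bar b)_+\,\Delta\ge a\,\Delta-\frac{\bar b-b}{4}\ge b\,\Delta+\frac{(a-b)^2}{2}-\frac{\bar b-b}{4}.
\]
Integrating and using \eqref{eq:excess}, we obtain
\begin{equation}\label{eq:drop}
P+\int(a-b)^2\,\d\sigma\le C\,t\,\EE.
\end{equation}

\step{4}
We apply \eqref{eq:backward} with $\chi:=v\,(1+v)$. Its right-hand side is at most $P+Ct^2\int\chi\,\d\meas$. Since $\nu_{s+t}\ge0$, we may add the inequality
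\[
t\int\d\chi\big(V(\d\psi_{s+t})\big)\,\d\meas\le C_0\,t\int\chi\,\d\meas.
\]
By \eqref{eq:elliptic}, \eqref{eq:mass}, and \eqref{eq:drop},
\[
c\,t\,h\int\|\d v\|^2\,\d\meas\le P+C\,t\int v\,\d\meas\le C\,t\,\EE.
\]
This is the first claim.

On $E$ we have $w\le v\circ\Phi$, because $e$ vanishes on $Z$. Moreover, $(u-w)_+\le|a-b|$ on the support of $\sigma$. Hence \eqref{eq:jacobian}, \eqref{eq:drop}, and the Cauchy--Schwarz inequality on $\{u>0\}$ give
\[
\int(\Phi_*u-v)_+\,\d\meas\le C\int(u-w)_+\,\d\meas\le C\sqrt t\,\EE.
\]
Finally, by \eqref{eq:mass} and \eqref{eq:jacobian},
\[
\int(v-\Phi_*u)\,\d\meas\le\int u\,\d\meas-\e^{-Ct}\int_Eu\,\d\meas\le C\,t\,\EE.
\]
The last two estimates prove the second claim.
\end{proof}

\subsection{The shortening principle}

A map is \emph{piecewise bi-Lipschitz} if almost all of its domain is covered by countably many Borel sets on which it is bi-Lipschitz.

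\begin{proposition}[Short times]\label{pr:short}
There is $t_0>0$ such that, for $t\le t_0$, the map $\Phi$ of Lemma~\ref{le:map} is piecewise bi-Lipschitz.
\end{proposition}

\begin{proof}
By symmetry, it suffices to show that $\Phi^{-1}$ is Lipschitz on countably many sets covering almost all of $E'$. By Lemma~\ref{le:nu} and Lebesgue's differentiation theorem, there is $C_1$ such that the sets
\begin{align*}
E_k:=\big\{x\in E\ \big|\ &\omega[B_r(x)]\le C_1t\,\meas[B_r(x)]\text{ and}\\
&\bar\omega[B_r(\Phi(x))]\le C_1t\,\meas[B_r(\Phi(x))]\text{ for all }r\le1/k\big\}
\end{align*}
exhaust almost all of $E$. Let $Y_{k,j}$ be the set of points $y\in\Phi(E_k)$ at which $\Phi^{-1}$ is approximately continuous and
\[
\meas[B_r(y)\setminus\Phi(E_k)]\le t\,\meas[B_r(y)]\qquad\text{for all }r\le1/j.
\]
These sets cover almost all of $E'$. Fix $y\in Y_{k,j}$, and let $r$ be small depending only on $k$, $j$, and $t$. Put $B:=B_r(y)$ and $\eta:=\sqrt t$. The constants below do not depend on $k$, $j$, $r$, or $t$.

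\step{1}
We construct a cutoff function for $\Phi^{-1}(\lambda B)$. Let $u_0$ be a $1/r$-Lipschitz function with values in $[0,1]$ which equals $1$ on $\lambda B$ and vanishes outside $2\lambda B$. Proposition~\ref{pr:transfer} for $\Phi^{-1}$ yields $\chi\ge0$ with
\[
r^2\int\|\d\chi\|^2\,\d\meas\le C\,\meas[B],\qquad\|\chi-(\Phi^{-1})_*u_0\|_{L^1(\meas)}\le C\,\eta\,\meas[B].
\]
In particular, $\int\chi\,\d\meas\le C\,\meas[B]$ and $\meas[\{\chi>1/4\}\setminus E_k]\le C\,\eta\,\meas[B]$. Set
\[
r':=\sqrt\eta\,r,\qquad A:=\big\{x\in E_k\mid(\chi)_{B_{r'}(x)}\ge1/8\big\}.
\]
By \eqref{eq:PI} and telescoping, $|\chi(x)-(\chi)_{B_{r'}(x)}|$ is at most $Cr'$ times the local maximal function of $\|\d\chi\|$ at $x$. The maximal inequality in $L^2$ therefore gives
\begin{equation}\label{eq:A}
\meas[\{\chi>1/4\}\setminus A]\le C\,\eta\,\meas[B].
\end{equation}
Define
\[
\chi_1:=\min\big\{1,\ (4\chi-1)_+,\ \big(1-\met(\cdot,A)/r'\big)_+\big\}.
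\]
The set $\{\chi_1>0\}$ is covered by the fivefold enlargements of disjoint balls of radius $r'$ centered in $A$. The total measure of these balls is at most $8\int\chi\,\d\meas$. Since $A\subset E_k$, it follows that $\omega[\{\chi_1>0\}]\le C\,t\,\meas[B]$. Furthermore,
\[
\|\d\chi_1\|\le4\,\|\d\chi\|+\frac1{r'}\,1_{\{\chi>1/4\}\setminus A}\qquad\text{a.e.},
\]
so \eqref{eq:A} gives $r^2\int\|\d\chi_1\|^2\,\d\meas\le C\,\meas[B]$. Lastly, $\chi_1=1$ on $\Phi^{-1}(\lambda B)$ outside a set of measure $C\,\eta\,\meas[B]$.

\step{2}
Let $J:=\lceil1/\eta\rceil$. For a Borel set $Q\subset E$, let $Q^+:=\{x\in E\mid\met(x,Q)<Jr\}$. We claim that, with $\beta:=C\sqrt\eta$,
\begin{equation}\label{eq:dichotomy}
\min\big\{\meas[B\cap\Phi(Q)],\ \meas[B\cap\Phi(E\setminus Q^+)]\big\}\le\beta\,\meas[B].
\end{equation}
Choose $i\in\{0,\dots,J-1\}$ such that the shell $\{ir<\met(\cdot,Q)<(i+1)r\}$ meets $\Phi^{-1}(\lambda B)$ in measure at most $C\,\eta\,\meas[B]$. Apply Proposition~\ref{pr:transfer} to
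\[
u:=\min\big\{\chi_1,\ \big(i+1-\met(\cdot,Q)/r\big)_+\big\},
\]
for which $\EE\le C\,\meas[B]$ by Step~1. On $\lambda B$, the function $\Phi_*u$ takes only the values $0$ and $1$, outside a set of measure $C\,\eta\,\meas[B]$. So the set $D:=\lambda B\cap\{1/4<v<3/4\}$ has measure at most $C\,\eta\,\meas[B]$.

As in De Giorgi's isoperimetric lemma, we apply \eqref{eq:PI} to the truncation of $v$ at the levels $1/4$ and $3/4$. This gives
\begin{align*}
&\min\big\{\meas[B\cap\{v\ge3/4\}],\ \meas[B\cap\{v\le1/4\}]\big\}\\
&\qquad\qquad\le C\,r\int_D\|\d v\|\,\d\meas\le C\sqrt\eta\,\meas[B].
\end{align*}
Up to errors of measure $C\,\eta\,\meas[B]$, these two sets contain the two sets in \eqref{eq:dichotomy}. The claim follows.

\step{3}
By doubling, we can partition $E$ into cells of diameter at most $2Jr$ and color them with $n_0$ colors, so that cells of the same color are at distance at least $Jr$. The number $n_0$ depends only on the doubling constant. The images under $\Phi$ of the cells of some color cover at least $\meas[B]/(2n_0)$ of $B$.

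Let $t_0$ be so small that $8n_0\beta<1$. If each of these images covered at most $\beta\,\meas[B]$, we could split the cells into two groups contradicting \eqref{eq:dichotomy}. So some cell $Q$ has $\meas[B\cap\Phi(Q)]>\beta\,\meas[B]$. By \eqref{eq:dichotomy}, the set $Q(y,r):=Q^+$ satisfies
\[
\operatorname{diam}Q(y,r)\le4Jr,\qquad\meas\big[B_r(y)\setminus\Phi\big(Q(y,r)\big)\big]\le2\beta\,\meas[B_r(y)].
\]
Decreasing $t_0$ and using doubling, we see that $Q(y,r)$ meets $Q(y',r/2)$ whenever $y,y'\in Y_{k,j}$ and $\met(y,y')\le r/2$. In particular, the sets $Q(y,2^{-i}r)$ form a chain. By approximate continuity, this chain converges to $\Phi^{-1}(y)$. Hence
\[
\met\big(\Phi^{-1}(y),\Phi^{-1}(y')\big)\le C\,J\,\met(y,y')
\]
for sufficiently close $y,y'\in Y_{k,j}$.
\end{proof}

\begin{theorem}[Shortening principle]\label{th:short}
Let $\pi$ be a geodesic plan in $U$, let $s,s'\in(0,1)$, and let $\varepsilon>0$. Then there are $L\ge1$ and a compact set $\Gamma$ of geodesics with $\pi[\Gamma]>1-\varepsilon$ such that
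\[
L^{-1}\,\met(\gamma_s,\gamma'_s)\le\met(\gamma_{s'},\gamma'_{s'})\le L\,\met(\gamma_s,\gamma'_s)\qquad\text{for all }\gamma,\gamma'\in\Gamma.
\]
\end{theorem}

\begin{proof}
Assume $s<s'$. The compact set $\{(r,\gamma_r)\mid r\in[s,s'],\ \gamma\in\supp\pi\}$ is covered by finitely many sets $I\times B_{\varrho/2}$ from Lemma~\ref{le:potential}. Divide $[s,s']$ into steps $[r,r+t]$ of small length. Restrict the law of $(\gamma_r,\gamma_{r+t})$ to the event that one of its two points lies in one of these balls. The result is a measure on the corresponding set $Z$.

By Lemma~\ref{le:map} and Proposition~\ref{pr:short}, $\gamma_r$ and $\gamma_{r+t}$ are thus related $\pi$-a.e.\ by a piecewise bi-Lipschitz bijection. All marginals are absolutely continuous, so we may compose these bijections. Finally, an injective map which is bi-Lipschitz on each of finitely many disjoint compact sets is bi-Lipschitz on their union.
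\end{proof}

\section{Rectifiability from the curvature-dimension condition}\label{sc:rect}

\subsection{Flows and their directions}

Let $\pi$ be a geodesic plan. Theorem~\ref{th:short} for rational times shows that $\pi$-a.e.\ geodesic is determined by $x=\gamma_{1/2}$. We write $\gamma_s=\Phi_s(x)$. The map $\Phi_s$ is defined a.e.\ on the set where $\mu_{1/2}$ has positive density. For $s\in(0,1)$, both $\Phi_s$ and its inverse preserve null sets.

\begin{lemma}[Joint regularity]\label{le:joint}
The map $(x,s)\longmapsto(\Phi_s(x),s)$ is piecewise bi-Lipschitz with respect to $\meas\otimes\d s$.
\end{lemma}

\begin{proof}
By Lusin's theorem, we may assume that the domain is a compact set $X$ on which the geodesic depends continuously on $x$. Given $\varepsilon$ and $L$, consider the pairs $(s,X')$ such that $X'\subset X$ is compact, $\meas[X\setminus X']\le\varepsilon$, and $\Phi_s$ is $L$-bi-Lipschitz on $X'$. They form a compact set for the Hausdorff topology, which thus has a Borel section $s\longmapsto X'_s$. By Theorem~\ref{th:short}, the Borel sets $G=\{(x,s)\mid x\in X'_s\}$ cover almost all of $X\times(0,1)$ as $L$ and $1/\varepsilon$ run through $\N$.

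For a.e.\ $(x,s)\in G$ there is $\delta_0>0$ such that the $x$-section of $G$ misses at most $\delta/4$ of $(s-\delta,s+\delta)$, for all $\delta\le\delta_0$. If $(x,s)$ and $(x',s')$ are two such points with $|s-s'|\le\delta_0$, then $x,x'\in X'_{s''}$ for some $s''$ between $s$ and $s'$. The claim follows because the geodesics are equi-Lipschitz.
\end{proof}

A Lipschitz function on $U\times\R^k$ is a.e.\ differentiable with respect to $(\varphi,\Id)$. Indeed, by the theorems of Rademacher, Egorov, and Lusin, it is uniformly differentiable in the second variable, with continuous derivative, on a set of almost full measure. At density points of the sections of this set, we may add the two partial expansions. Piecewise Lipschitz maps for which preimages of null sets are null therefore have differentials in charts, and these obey the chain rule a.e. In particular, $\d\Phi_s$ is invertible a.e.

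We call $s\in(0,1)$ a \emph{regular time} if, for $\pi$-a.e.\ $\gamma$, the following are approximately continuous functions of $s'$ at $s$: the index of the chart containing $\gamma_{s'}$, the matrix $\d\Phi_{s'}(\gamma_{1/2})$, and the vector $(\varphi\circ\gamma)'(s')$. By Fubini's theorem, almost every time is regular.

A \emph{flow} is the family $\Theta_a:=\Phi_{s+a}\circ\Phi_s^{-1}$ associated with a plan and a regular time $s$. Its \emph{domain} is the set where $\mu_s$ has positive density. As $a\to0$, the differential $\d\Theta_a$ tends to the identity, and $\partial_a\Theta_a$ tends to the velocity at $a=0$. Both limits hold in the sense of density in $a$, at a.e.\ point of the domain. The \emph{direction} of the flow at $x=\gamma_s$ is $(\varphi\circ\gamma)'(s)/l(\gamma)$. By Lemma~\ref{le:velocity}, it is the future unit vector dual to $\d\psi_s$.

Taking essential unions over a countable base of open sets of vectors, we find a countable family of flows with the following property. If $\VV_x$ is the closure of the set of their directions at $x$, then the direction of \emph{every} flow belongs to $\VV_x$ a.e.\ on its domain.

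\begin{proposition}[All directions occur]\label{pr:directions}
For a.e.\ $x$, the set $\VV_x$ is the whole future unit hyperboloid.
\end{proposition}

\begin{proof}
Let $f$ be admissible, and set $G(x):=\inf_{v\in\VV_x}\d f(v)\ge0$. The hypothesis of Lemma~\ref{le:steep} holds for $f$ and $G$. Its conclusion shows that $G$ is finite, so $\VV_x\neq\emptyset$. It also shows that $G$ is a weak subslope of $f$. Indeed, along a causal path, at a.e.\ time of positive speed the pairs $(\gamma_s,\gamma_{s+h})$ are uniformly timelike as $h\downarrow0$, by Lemma~\ref{le:local}(i).

Thus $|\d f|\ge\inf_{v\in\VV_x}\d f(v)$. By the reverse Cauchy--Schwarz inequality, the unit vector dual to $\d f$ belongs to the closed set $\VV_x$. Applying this to positive rational combinations of two potentials from our countable family, we see that $\VV_x$ is a convex subset of hyperbolic space.

Suppose it is a proper subset. Then there are $v_0\in\VV_x$ and a covector $\xi\neq0$ with $\xi(v_0)=0$ and $\xi\ge0$ on $\VV_x$. Approximate $\xi$ by rational $\xi'$ with $\xi'-\xi$ future timelike, and apply Lemma~\ref{le:steep} to $\xi'\circ\varphi$. For every $\varepsilon>0$ we get
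\begin{equation}\label{eq:onesided}
\xi\big(\varphi(z)-\varphi(y)\big)\ge-o(r)\qquad\text{for }y,z\in B_r(x)\text{ with }l(y,z)\ge\varepsilon\,r.
\end{equation}
Choose $x_k\to x$ with $|\xi(\varphi(x_k)-\varphi(x))|\ge\|\xi\|\,r_k/2$, where $r_k:=\met(x,x_k)$. By time reversal, we may assume that the quantity inside the absolute value is positive.

Take a flow line through $x$ whose direction $v$ is close to $v_0$, and let $z_k$ be its point at proper time $R\,r_k$. For large $k$ we have $\met(x,z_k)\le2\,\d\tau(v_0)\,R\,r_k$. By (R1), we can thus fix $R$, depending only on $v_0$, such that $l(x_k,z_k)\ge R\,r_k/2$. If $v$ is chosen with $R\,\xi(v)\le\|\xi\|/4$, then
\[
\xi\big(\varphi(z_k)-\varphi(x_k)\big)\le-\|\xi\|\,r_k/4+o(r_k).
\]
This contradicts \eqref{eq:onesided}.
\end{proof}

\subsection{The structure theorem}

\begin{proposition}[Injectivity of charts]\label{pr:charts}
Each $\varphi_i$ is piecewise bi-Lipschitz on $U_i$.
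\end{proposition}

\begin{proof}
It suffices to show that every $D\subset U_i$ of positive measure contains a set of positive measure on which $\varphi$ is bi-Lipschitz. Put $n:=n_i$. By Proposition~\ref{pr:directions}, after shrinking $D$ there are flows $\Theta^1,\dots,\Theta^n$ whose velocities are continuous and linearly independent on $D$. We may assume that $D$ is compact and that the densities of the flows are bounded below on $D$. We may also assume that on $D$ the norms $\|\cdot\|$ are uniformly equivalent to the Euclidean one. For $a\in\R^n$ set
\[
\Psi(x,a):=\Theta^n_{a_n}\circ\dots\circ\Theta^1_{a_1}(x),
\]
on the set where all intermediate points and the endpoint lie in $D$.

The measures $(\Theta^j_a)_\sharp(\meas|_D)$ are at most $C\,\meas$, and $\Theta^j_a\to\Id$ uniformly as $a\to0$. So the domain of $\Psi$ fills a proportion of $D\times(-\varepsilon,\varepsilon)^n$ which tends to $1$ as $\varepsilon\to0$. Let $\mathsf A$ and $\mathsf B$ be the differentials of $\varphi\circ\Psi$ in $x$ and in $a$. By the chain rule and the choice of regular times, $\mathsf B$ is close to the matrix of the $n$ velocities on most of this domain.

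Together with Lemma~\ref{le:joint}, this gives a set $G$ of positive measure on which $(x,a)\longmapsto(\Psi(x,a),a)$ is bi-Lipschitz and $\mathsf A$, $\mathsf B$, $\mathsf B^{-1}$ are bounded. Constants now depend on $G$, but not on the small number $\delta$ below.

There is a constant matrix $\mathsf L$ with $|\mathsf L|\le C$ such that $|\mathsf A+\mathsf B\mathsf L|\le\delta$ on a subset $G'\subset G$ of positive measure. The shear $(x,a)\longmapsto(x,a+\mathsf L\varphi(x))$ preserves $\meas\otimes\d a$. Hence, for a set of $a$ of positive measure, the map
\[
R(x):=\Psi\big(x,a+\mathsf L\varphi(x)\big),\qquad x\in D_a:=\big\{x\mid\big(x,a+\mathsf L\varphi(x)\big)\in G'\big\},
\]
has a domain of positive measure. It is $C$-Lipschitz, and
\begin{equation}\label{eq:return}
\met(x,x')\le C\,\met\big(R(x),R(x')\big)+C\,|\varphi(x)-\varphi(x')|.
\end{equation}

Let $z$ range over a countable dense subset of $U$, and let $u_z$ be a $C$-Lipschitz extension of $\met(z,R(\cdot))$. By Fubini's theorem, we can choose $a$ so that the chain rule applies to all $u_z$ a.e.\ on $D_a$. There it gives $\|\d u_z\|\le C\,|\mathsf A+\mathsf B\mathsf L|\le C\,\delta$.

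Let $D'\subset D_a$ be a set of positive measure such that $\meas[B_r(x)\setminus D_a]\le\delta\,\meas[B_r(x)]$ for all $x\in D'$ and all $r$ below a fixed bound. The mean of $\|\d u_z\|$ on these balls is at most $C\,\delta$. By \eqref{eq:PI} and telescoping, $|u_z(x)-u_z(x')|\le C\,\delta\,\met(x,x')$ for close $x,x'\in D'$, uniformly in $z$. Taking the supremum over $z$ gives
\[
\met\big(R(x),R(x')\big)\le C\,\delta\,\met(x,x').
\]
For small $\delta$, this term is absorbed into the left-hand side of \eqref{eq:return}.
\end{proof}

For a vector $w$ at $x$, let $F_x(w)$ be its length for the scalar product dual to $g_x$ if $w$ is future timelike, and let $F_x(w):=0$ otherwise.

\begin{theorem}[Structure theorem]\label{th:main}
Let $(M,\met,l,\meas)$ be a connected, globally hyperbolic, uniformly regular, infinitesimally Minkowskian space satisfying $\wTCD^e_q(K,N)$ for some $q\in(0,1)$, $K\in\R$, and $N\in[1,\infty)$. Then there are an integer $n\in[1,N]$, countably many Borel sets $M_i$ covering $\meas$-almost all of $M$, and Lipschitz maps $\varphi_i\colon M\longrightarrow\R^n$ with the following properties.
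\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The map $\varphi_i$ is bi-Lipschitz on $M_i$, and $(\varphi_i)_\sharp(\meas|_{M_i})$ is absolutely continuous with respect to the Lebesgue measure.
\item On $M_i$ there is a Borel field $g$ of Lorentzian scalar products such that $|\d f|^2=g(\d f,\d f)$ a.e.\ for every locally Lipschitz causal function $f$.
\item For a.e.\ $x\in M_i$,
\[
\lim_{r\to0}\frac1r\sup_{y,z\in B_r(x)}\big|l_+(y,z)-F_x\big(\varphi_i(z)-\varphi_i(y)\big)\big|=0.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Cover $M$ by countably many sets $U$ as above, and let the $M_i$ be the bi-Lipschitz pieces given by Proposition~\ref{pr:charts}. By De Philippis--Marchese--Rindler \cite{DMR}, the image of the measure under any Cheeger chart of a Lipschitz differentiability space is absolutely continuous. This proves (i), with a dimension $n_i$ that may so far depend on $i$. Item (ii) is contained in Propositions~\ref{pr:tensor} and~\ref{pr:elliptic}. At a.e.\ $x\in M_i$ we have $c\,r^N\le\meas[B_r(x)]\le C_x\,r^{n_i}$ for small $r$, so $n_i\le N$. Also $n_i\ge1$, since $\d\tau\neq0$.

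We next show that the dimension is constant. Let $W,W'\subset U$ be open sets with $\overline W\times\overline{W'}\subset\{l>0\}$. Let $D\subset W\cap M_i$ and $D'\subset W'\cap M_j$ be compact sets of positive measure, and join their uniform measures by Theorem~\ref{th:good}. The marginals have uniformly bounded densities and are weakly continuous in time. Hence $\mu_s[D]\to1$ as $s\to0$, and $\mu_{s'}[D']\to1$ as $s'\to1$.

By Theorem~\ref{th:short}, a subset of $D$ of positive measure is bi-Lipschitz equivalent to a subset of $D'$ of positive measure. Comparing Hausdorff dimensions and using (i), we get $n_i=n_j$. The dimension is thus essentially constant on $W$. Every point has such a neighborhood $W$, and $M$ is connected.

To prove (iii), let $x$ be a typical point of $M_i$. Let $r\to0$ along a sequence, with $y,z\in B_r(x)$ such that
\[
\frac{\varphi(z)-\varphi(y)}{r}\to w,\qquad\frac{l_+(y,z)}{r}\to L.
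\]
We must show that $L=F_x(w)$. If $L>0$, apply Lemma~\ref{le:steep} to $\xi\circ\varphi$ with $G=\inf_{\VV}\xi$, for rational future timelike $\xi$. It gives $\xi(w)\ge|\xi|\,L$. Hence $F_x(w)\ge L$, which is trivial for $L=0$.

Conversely, suppose $F_x(w)>0$. Since $x$ is a density point of $M_i$,
\begin{equation}\label{eq:almost}
\met(z,z')\le C\,|\varphi(z)-\varphi(z')|+o(r)
\end{equation}
for points $z'$ at distance $O(r)$ from $x$. Let $\delta>0$. By Proposition~\ref{pr:directions} and Egorov's theorem, $x$ is a density point of a set $D$ in the domain of some flow with the following property. For every $y'\in D$, and uniformly for small $a>0$, the point at proper time $a$ on the flow line from $y'$ has coordinates within $\delta a$ of $\varphi(y')+a\,w/F_x(w)$.

Choose $y'\in D$ with $\met(y,y')=o(r)$, and let $z'$ be the point at proper time $F_x(w)\,r$ on its flow line. By \eqref{eq:almost}, $\met(z,z')\le C\,\delta\,r+o(r)$. The pair $(y',z')$ is therefore uniformly timelike, independently of $\delta$, and (R1) gives $L\ge F_x(w)-C\,\delta$. Letting $\delta\to0$ completes the proof.
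\end{proof}

\begin{remark}[Tangent spaces]
At a.e.\ $x\in M_i$, the point $\varphi_i(x)$ is a Lebesgue point of the density in (i), and this density is positive there. Thus the maps $(\varphi_i-\varphi_i(x))/r$ are asymptotically onto a neighborhood of the origin, and they send the rescaled measures to a multiple of the Lebesgue measure. Together with \eqref{eq:almost} and (iii), this says that the blow-up of $(M,l,\meas)$ at $x$ is unique and equal to the $n$-dimensional Minkowski space.
\end{remark}

\begin{remark}[The role of uniform regularity]
The proof is local. If uniform regularity holds only on an open subset of $M$, the theorem holds there, with $n$ constant on each connected component. The hypothesis supplies the doubling property, the Poincar\'e inequality, and the uniform ellipticity \eqref{eq:elliptic}. Our argument does not apply where it fails.
\end{remark}

\end{document}
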